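\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Spectral data from arbitrary frequency approximants]{Quasi-periodic Schr\"odinger operators and arbitrary frequency approximants: the sharp regularity threshold}
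\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a one-frequency Schr\"odinger operator with potential $v$, let $S_+$ be the union over the phase of the spectra, and $S_-$ the intersection of the absolutely continuous spectra. We determine how regular $v$ must be for these sets to depend continuously, in Lebesgue measure, on the frequency. If $v'$ has a modulus of continuity $\omega$ with
$\int_0 \omega(t)\,\big(t\log\frac1t\sqrt{\log\log\frac1t}\big)^{-1}dt<\infty$,
then $S_-$ is continuous at every frequency and $S_+$ at every irrational one. If the integral diverges, both statements can fail at any prescribed frequency. This extends theorems of Jitomirskaya--Marx and Jitomirskaya--Li--Shao from analytic potentials to the optimal class of this kind.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/\Z$ and $v\in\mathcal C^1(\T,\R)$. We study the operators
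\begin{equation}
(H_{\beta,\theta}u)_n=u_{n-1}+u_{n+1}+v(\theta+n\beta)u_n,\qquad u\in\ell^2(\Z),
\end{equation}
as the frequency $\beta\in\T$, rational or not, varies. Write $\sigma(\beta,\theta)$ for the spectrum. As in \cite{AMS,JM}, put
\begin{equation}
S_+(\beta)=\bigcup_{\theta\in\T}\sigma(\beta,\theta),\qquad
S_-(\beta)=\begin{cases}\bigcap_{\theta\in\T}\sigma(\beta,\theta),&\beta\text{ rational},\\ \Sigma_{\rm ac}(\beta),&\beta\text{ irrational}.\end{cases}
\end{equation}
Here $\Sigma_{\rm ac}(\beta)$ is the essential support of the absolutely continuous (ac) spectrum. It is defined up to Lebesgue null sets and does not depend on $\theta$ \cite{LS}.

Jitomirskaya and Marx \cite{JM} proved that if $v$ is analytic and $\alpha$ is irrational, then there are rationals $p_n/q_n\to\alpha$ along which the indicator functions of $S_\pm(p_n/q_n)$ converge a.e. to those of $S_\pm(\alpha)$. The statement for $S_-$ is known as Last's intersection spectrum conjecture. They asked whether analyticity can be relaxed, and what happens to $S_-$ at rational $\alpha$. For analytic $v$ the second question was recently answered by Jitomirskaya, Li and Shao \cite{JLS}, who showed that $S_-$ is continuous in measure on all of $\T$.

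We show that this continuity, along arbitrary approximants, needs very little more than one derivative, and we find exactly how much. A \emph{modulus of continuity} is a continuous, non-decreasing, concave function $\omega\not\equiv0$ with $\omega(0)=0$. The relevant condition is
\begin{equation}\label{eq_cond}
\int_0^{1/100}\frac{\omega(t)\,dt}{t\,\log(1/t)\,\sqrt{\log\log(1/t)}}<\infty .
\end{equation}

\begin{theorem}\label{thm_main}
Let $v\in\mathcal C^1(\T,\R)$ satisfy $\|v'(\cdot+t)-v'\|_{L^2}\le\omega(|t|)$, where $\omega$ obeys \eqref{eq_cond}. Then
\begin{itemize}
\item[(i)] $\lim_{\beta\to\alpha}|S_-(\beta)\,\triangle\, S_-(\alpha)|=0$ for every $\alpha\in\T$,
\item[(ii)] $\lim_{\beta\to\alpha}|S_+(\beta)\,\triangle\, S_+(\alpha)|=0$ for every irrational $\alpha$.
\end{itemize}
\end{theorem}

Let $\mathcal C^{1,\omega}$ be the class of $v\in\mathcal C^1$ with $\|v'(\cdot+t)-v'\|_\infty=O(\omega(|t|))$. Condition \eqref{eq_cond} cannot be weakened, even if the modulus is measured in this stronger norm.

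\begin{theorem}\label{thm_sharp}
Suppose that $\omega$ violates \eqref{eq_cond}, and let $\alpha\in\T$ be arbitrary. Then there are $v\in\mathcal C^{1,\omega}$ and rationals $r_n\to\alpha$ such that
\[
|S_+(\alpha)|\ge|S_-(\alpha)|>3,\qquad |S_-(r_n)|\to0,\qquad |S_+(r_n)|<1 .
\]
\end{theorem}

\begin{coro}
Fix $\alpha\in\T$ and a modulus of continuity $\omega$. The function $\beta\mapsto|S_-(\beta)|$ is continuous at $\alpha$ for all $v\in\mathcal C^{1,\omega}$ if and only if \eqref{eq_cond} holds. For irrational $\alpha$ the same is true of $\beta\mapsto|S_+(\beta)|$.
\end{coro}

\begin{remark}
\begin{enumerate}
\item For $\omega(t)=(\log\log\frac1t)^{-s}$, condition \eqref{eq_cond} means $s>1/2$. In particular Theorem \ref{thm_main} covers every $v$ with a H\"older or Dini continuous derivative. There is no smallness assumption and no arithmetic assumption.
\item Convergence in measure gives a.e. convergence along a subsequence. So under the hypothesis of Theorem \ref{thm_main}, \emph{every} sequence of rationals tending to an irrational $\alpha$ has a subsequence for which the conclusion of \cite[Theorem 1.1]{JM} holds.
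\item Already for the almost Mathieu operator, a.e. convergence can fail along the full sequence, and (ii) can fail at rational $\alpha$ \cite{JLS,AMS}.
\item For analytic $v$ the Lyapunov exponent is continuous \cite{BJ}, so $\Sigma_{\rm ac}$ agrees up to a null set with the closed ac spectrum used in \cite{JM,JLS}. We do not claim this agreement for general $v$.
\item The proof gives no rate of convergence, and it is specific to one frequency.
\end{enumerate}
\end{remark}

The main difficulty is that nothing is known about the continued fraction of $\beta$ beyond the part it shares with $\alpha$. One must show that ac spectrum which is visible at one finite scale survives all later scales, whatever they are. In the analytic case this is supplied by the KAM theory of \cite{AFK}. We use no reducibility theorem. Instead we follow the Weyl function as the complex energy approaches the real axis. On average over the energy, its derivative in the phase contracts, by Plancherel's theorem. Away from resonances, this forces its derivative in the energy to contract as well. The result is Proposition \ref{prop_stab}.

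The shape of \eqref{eq_cond} comes from two effects. A loss of ac spectrum at a denominator $q$ takes hold only if the next denominator exceeds a power of $q$ higher than the first. Hence losses occur at doubly exponentially growing scales. Their sizes are governed by the Fourier coefficients of $v'$ at these scales, which are square summable.

The paper is organized as follows. Section \ref{sec_prelim} collects known facts, and Section \ref{sec_weyl} derives the identities for the Weyl function. Section \ref{sec_outline} states Proposition \ref{prop_stab} and reduces it to two lemmas, which are proved in Sections \ref{sec_contr} and \ref{sec_count}. Section \ref{sec_flat} verifies its hypothesis. Theorems \ref{thm_main} and \ref{thm_sharp} are proved in Sections \ref{sec_main} and \ref{sec_sharp}. The appendix treats closed gaps at rational frequencies.

\subsection{Further historical remarks}
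The earlier work on non-analytic potentials cited here concerns continued fraction approximants of an irrational $\alpha$. Zhao \cite{Z1} proved the intersection spectrum conjecture for sufficiently smooth $v$ and a.e. $\alpha$. Cheng, Ge, You and Zhou \cite{CGYZ} proved it for all irrational $\alpha$ and Gevrey potentials of exponent larger than $1/2$. For the measure of $S_+$ see \cite{AMS,L,JK,JMa,Z2}. Continuity of $S_-$ on all of $\T$ was first obtained for the almost Mathieu operator, by Gorodetski and Kleptsyn \cite{GK}.

Several of our steps have precedents. Entering a perturbative regime at a small scale by means of Kotani theory is the strategy of \cite{AK,AFK}. Averaging oscillatory sums over the energy is familiar from \cite{CK}. The $L^1$ continuity of the Lyapunov exponent was exploited in \cite{AD}. Near a rational frequency we first run an adiabatic estimate up to the next denominator, as is done for analytic $v$ in \cite{JLS}. The intervals of phases with large transfer matrices in Section \ref{sec_main} are in the spirit of \cite{JK,JMa}. Finally, the recursion \eqref{eq_F} is a variant of the classical constructions of bounded functions with prescribed lacunary coefficients, see \cite{Fo}.

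\section{Preliminaries}\label{sec_prelim}

Integrals without limits are over $\T$. Throughout, $M\ge1$ is a bound for $\|v\|_\infty+\|v'\|_\infty$. By Cauchy condensation, \eqref{eq_cond} is equivalent to
\begin{equation}\label{eq_cond2}
\sum_p 2^{p/2}\omega(t_p)<\infty
\end{equation}
for one, and then every, sequence with $\log\log(1/t_p)\asymp2^p$.

Let $A_t(\theta)$ be the $t$-step transfer matrix, and let $L_\beta(z)=\inf_t\frac1t\int\log\|A_t\|$ be the Lyapunov exponent at energy $z$. By Floquet theory in the rational case, and by the Ishii--Pastur--Kotani theorem \cite{S} in the irrational case,
\begin{equation}\label{eq_Z}
S_-(\beta)=\{E\in\R: L_\beta(E)=0\}.
\end{equation}
By the Thouless formula, $L_\beta(z)=\int_\R\log|z-x|\,dN_\beta(x)$, where $dN_\beta$ is the phase-averaged density of states. This measure has support $S_+(\beta)$ and is weakly continuous in $\beta$. Since $x\mapsto\log|\cdot-x|$ is continuous into $L^1_{\rm loc}(\R)$,
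\begin{equation}\label{eq_L1}
L_\beta\to L_\alpha\quad\text{in }L^1_{\rm loc}(\R)\quad\text{as }\beta\to\alpha .
\end{equation}
By \cite{AMS}, the Hausdorff distance of $S_+(\beta)$ and $S_+(\beta')$ is at most $C_M|\beta-\beta'|^{1/2}$.

By the \emph{denominators} of $\beta$ we mean those of its continued fraction approximants. If $\beta$ is rational, the successor of the last one is $\infty$. For consecutive denominators $q<q'$ we have $\dist(q\beta,\Z)\le1/q'$. Any $q$ consecutive multiples of $\beta$ are $1/(2q)$-separated in $\T$ and leave no gap longer than $2/q$. Put
\[
Tf=f(\cdot-\beta),\qquad \cS_q=1+T+\dots+T^{q-1}.
\]
The Denjoy--Koksma inequality states that $\|\cS_qf\|_\infty\le\int|f'|$ if $\int f=0$.

\begin{fact}\label{fact_floquet}
The spectrum of a $q$-periodic operator consists of $q$ bands, whose edges are the periodic and antiperiodic eigenvalues. Each band is parametrized monotonically by the Floquet multiplier $e^{i\Phi}$, $\Phi\in[0,\pi]$. If the Bloch wave $\varphi$ is normalized over one period, then $|dE/d\Phi|=2|J|$, where the current $J=\im\varphi_{n+1}\bar\varphi_n$ is independent of $n$.
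\end{fact}

Thus the energies in one band with $|J|\le x$ have measure at most $2\pi x$. Always $|J|\le1/q$, so a band has length at most $2\pi/q$.

We also use the Combes--Thomas estimate: if $\dist(E,\sigma(H))\ge\gamma$ and $\gamma\le1$, then $|(H-E)^{-1}(n,n')|\le C\gamma^{-1}e^{-c\gamma|n-n'|}$.

\section{The Weyl function and a Chambers-type formula}\label{sec_weyl}

Fix $\beta$ and $z=E+i\eta$ with $\eta>0$. Let $u$ be the solution of $H_{\beta,\theta}u=zu$ which is square summable at $-\infty$ and has $u_0=1$. The Weyl function $m(\theta)=u_1$ takes values in the upper half plane, is holomorphic in $z$, and satisfies
\begin{equation}\label{eq_ric}
m=z-v-1/Tm .
\end{equation}
Let $g(\theta)=(H_{\beta,\theta}-z)^{-1}(0,0)$, and define
\[
y=\im m,\qquad \rho=\frac1{\im(-1/Tm)}=\frac1{y-\eta},\qquad k=\eta\rho,\qquad w(z)=\int\log m .
\]
Since $1+k=y\,T(|m|^2/y)$ and $\rho\ge Ty\ge1/T\rho$, we have
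\begin{equation}\label{eq_Lk}
2L_\beta(z)=2\re w=\int\log(1+k),\qquad \rho+T\rho\ge2 .
\end{equation}
Define the operators
\[
Uf=T\Big(\frac{\bar m}{m}f\Big),\qquad D=k^{-1}(1-U),\qquad G_\lambda=(D+\lambda)^{-1}\quad(\re\lambda>0).
\]
Let $G^+$ be defined like $G_1$, with $T$ in place of $U$. Writing $\|u\|^2=\sum_{n\le0}|u_n|^2=y/\eta$, one checks from \eqref{eq_ric} that
\[
G_1f=\|u\|^{-2}\sum_{n\le0}u_n^2\,f(\theta+n\beta),\qquad G^+f=\|u\|^{-2}\sum_{n\le0}|u_n|^2f(\theta+n\beta).
\]
Differentiating \eqref{eq_ric} gives the two quantities that we shall follow:
\begin{equation}
X:=\frac{\eta\,\partial_\theta m}{y}=-G_1v',\qquad Y:=\frac{\eta\,\partial_z m}{y}=G_11 .
\end{equation}
They depend continuously on $(v,\beta,z,\theta)$, with $v$ in $\mathcal C^1$. The half-line resolvent gives $\|\partial_\theta u\|\le M\|u\|/\eta$. From this, from $|X|\le M$ and from the resolvent identity,
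\begin{equation}\label{eq_lip}
\begin{gathered}
|\partial_\theta\log y|,\ |\partial_\theta\log\rho|\le M/\eta,\qquad |\partial_\theta g|\le M\im g/\eta,\\
|(G_1f)'|,\ |(G^+f)'|\le\|f'\|_\infty+4M\|f\|_\infty/\eta .
\end{gathered}
\end{equation}

Part (iii) of the next lemma describes the phase dependence of the $q$-step multiplier. It takes the place of Chambers' formula.

\begin{lemma}\label{lem_id}
\begin{itemize}
\item[(i)] $G_\lambda$ has norm at most $1/\re\lambda$ on $\mathcal C(\T)$ and on $L^2(\rho\,d\theta)$. In the latter space, $\int_\R\|G_{a+is}f\|^2ds\le\pi\|f\|^2/a$.
\item[(ii)] If $\|Y\|_\infty\le1/2$, then $\|k\|_\infty\le4\|Y\|_\infty$ and $|g-\frac i2\rho|\le C\|Y\|_\infty\,\rho$.
\item[(iii)] $w'=-\int g$ and $\int v'g=0$. If $\psi$ is the primitive of $v'g$ with mean zero, then for every $q\ge1$
\begin{equation}\label{eq_chambers}
|\cS_qT\log m-qw-\cS_q\psi|\le2\|X\|_\infty\dist(q\beta,\Z)/\eta .
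\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) The function $F=G_\lambda f$ solves $(1+\lambda k)F=kf+UF$. This equation is solved by a Neumann series, and evaluating it at a maximum of $|F|$ gives the first bound. As $U$ is unitary on $L^2(d\theta)$, we have $\re\int (DF)\bar F\rho\ge0$. So $e^{-tD}$ is a contraction of $L^2(\rho\,d\theta)$. Now use $G_\lambda=\int_0^\infty e^{-\lambda t}e^{-tD}dt$ and Plancherel's theorem.

(ii) The first bound follows from $k(1-Y)=Y-UY$. We have $g=1/(\tilde m-m)$, where $\tilde m$ is the solution of \eqref{eq_ric} in the lower half plane. Hence
\begin{equation}\label{eq_g}
|g|\le1/y,\qquad g=T(m+m^2g).
\end{equation}
For $F=1-2iy\bar g$ the last identity reads $(1+k)UF=F+k$. Therefore $(1+k)U(F+Y)=F+Y+k(Y+UY)$. At a maximum of $|U(F+Y)|$ this gives $\|F+Y\|_\infty\le2\|Y\|_\infty$. So $|F|\le3\|Y\|_\infty$, and $\rho=(1+k)/y$ completes the proof.

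(iii) Put $\Xi=g\,\partial_\theta m$, so that $|\Xi|\le|X|/\eta$. By \eqref{eq_ric} and \eqref{eq_g}, $\partial_\theta T\log m=v'g+\Xi-T\Xi$. Thus $\int v'g=0$. The same computation with $\partial_z$ gives $w'=-\int g$. Integrating and comparing means,
\[
T\log m(\theta)=w+\psi(\theta)+\int_{\theta-\beta}^\theta\Big(\Xi-\int\Xi\Big).
\]
Apply $\cS_q$. The integrals add up to one over $[\theta-q\beta,\theta]$, from which whole periods may be dropped.
\end{proof}

\begin{lemma}\label{lem_sup}
Let $\eta\le1$, $\|f\|_\infty\le M$ and $\|f'\|_\infty\le1/\eta$, and let $F$ be $G_1f$ or $G^+f$. For every denominator $q$ of $\beta$,
\[
\|F\|_\infty^4\le C_M\Big(q\eta+\frac1{q\eta}\Big)\int|F|^2\rho .
\]
\end{lemma}

\begin{proof}
With $A=5M^2$ we have $|F|\le A$, $|F'|\le A/\eta$ and $\big||F|-T|F|\big|\le Ak$. Let $x=\|F\|_\infty=|F(\theta_0)|$ and $\theta_j=\theta_0-j\beta$. Take the least $t$ with $\sum_{j<t}k(\theta_j)>x/(4A)$. By \eqref{eq_Lk}, $t-1\le2/\eta$. For $j<t$ and $|\theta-\theta_j|\le x\eta/(4A)$ we have $|F(\theta)|\ge x/2$ and $\rho(\theta)\ge e^{-M}\rho(\theta_j)$. The integrals of $|F|^2\rho$ over these $t$ intervals therefore add up to at least $x^4/C_M$. By separation, the intervals overlap at most $C(1+q\eta)(1+1/(q\eta))$ times.
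\end{proof}

\subsection{Changing the energy}
Keep $z$ as a base point. For $\re\lambda>0$, let $m_\lambda,X_\lambda,Y_\lambda$ be the quantities at energy $E+i\eta\lambda$. Put
\[
b=b_\lambda=\frac{m_\lambda-m}{m_\lambda-\bar m},\qquad \chi=\frac{(1-b)^2}{y},\qquad W=\eta\chi\,\partial_\theta m_\lambda .
\]
Thus $|b|<1$ is the pseudo-hyperbolic distance between $m$ and $m_\lambda$. Direct computation gives $2\partial_\lambda b=\eta\chi\,\partial_zm_\lambda$, which equals $Y$ at $\lambda=1$, and
\begin{equation}\label{eq_conv}
|X_\lambda|=\frac{\re\lambda\,|W|}{1-|b|^2},\qquad |Y_\lambda|=\frac{2\re\lambda\,|\partial_\lambda b|}{1-|b|^2},\qquad 2i\eta\,\partial_\theta b=W-(1-b)(X-b\bar X).
\end{equation}
Replacing $m$ and $m_\lambda$ by $-1/Tm$ and $-1/Tm_\lambda$ turns $b$ into $Ub$. So the difference of the two equations \eqref{eq_ric} reads $(1+k)\frac{b}{1-b}=k\frac{\lambda-1}2+\frac{Ub}{1-Ub}$, that is, $Db=(1-Ub)\big(\frac{\lambda-1}{2}(1-b)-b\big)$. In particular $|b-Ub|\le C(1+|\lambda|)k$, and
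\begin{equation}\label{eq_b}
(D+\lambda)b=\tfrac{\lambda-1}2+e_\lambda,\qquad |e_\lambda|\le C(1+|\lambda|)^2(|b|^2+k),
\end{equation}
with $e_\lambda$ holomorphic in $\lambda$. By the resolvent identity,
\begin{equation}\label{eq_b2}
b=\tfrac{\lambda-1}2\big(Y+(1-\lambda)G_\lambda Y\big)+G_\lambda e_\lambda .
\end{equation}
Define a function $\tilde\lambda$ on $\T$ by $1+k\tilde\lambda=(1+k)(1-Ub)^2/(1-b)^2$. If $|b|\le1/2$ and $k\le1$, then
\begin{equation}\label{eq_tl}
|\tilde\lambda|\le C(1+|\lambda|),\qquad|\tilde\lambda-\lambda|\le C(1+|\lambda|)^2(|b|+k).
\end{equation}
Since $1-Ub=T((1-b)m_\lambda/m)$, every function $F$ satisfies
\begin{equation}\label{eq_mult}
\frac{UF}{1+k\tilde\lambda}=\chi\,T\Big(\frac{F}{\chi m_\lambda^2}\Big).
\end{equation}
Differentiating \eqref{eq_ric} for $m_\lambda$ in $\theta$ and in $z$ therefore gives
\begin{equation}\label{eq_W}
(D+\tilde\lambda)W=-v'(1-Ub)^2,\qquad (D+\tilde\lambda)\,2\partial_\lambda b=(1-Ub)^2 .
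\end{equation}
The first of these equations can be rewritten as
\begin{equation}\label{eq_W2}
W=X+(1-\lambda)G_\lambda X+G_\lambda\big(2v'Ub-v'(Ub)^2+(\lambda-\tilde\lambda)W\big).
\end{equation}

\begin{lemma}\label{lem_change}
Let $\cK\subset\{\re\lambda>0\}$ be compact. If $\|Y\|_\infty$ is small enough, depending on $\cK$ and $M$, then for $\lambda\in\cK$
\[
\|b_\lambda\|_\infty+\|Y_\lambda\|_\infty\le C_{\cK}\|Y\|_\infty,\qquad\|X_\lambda\|_\infty\le C_{\cK,M}(\|X\|_\infty+\|Y\|_\infty).
\]
\end{lemma}

\begin{proof}
Work on a larger compact convex set containing $1$. By \eqref{eq_b2} and Lemma \ref{lem_id}, $\|b\|_\infty\le C_\cK(\|Y\|_\infty+\|b\|_\infty^2)$. As $b_1=0$, continuity in $\lambda$ gives the bound on $b$. The other bounds follow from \eqref{eq_conv}, Cauchy's estimate and \eqref{eq_W2}.
\end{proof}

\section{Outline of the argument -- four ways to fail}\label{sec_outline}

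\begin{definition}
Let $q_*$ be a denominator of $\beta$. An energy $E$ is \emph{$(K,\varepsilon)$-flat at scale $q_*$} if, at $z=E+i/q_*$,
\[
\int\rho<K,\qquad\|X\|_\infty+\|Y\|_\infty<\varepsilon,\qquad\|v'-k^{-1}(P-TP)\|_\infty<\varepsilon
\]
for some $P\in\mathcal C(\T)$ with $\|P\|_\infty<K$.
\end{definition}

Regularity of $v$ beyond $\mathcal C^1$ enters through a single quantity. Let $q_n$ be the denominators of $\beta$, and let $\ell_n=\log(q_n/q_*)$. For $t\ge3$ put
\begin{equation}
\Omega_t=\sum_{n:\ \ell_n\ge t}\min\Big\{1,\frac{1+\ell_{n+1}-\ell_n}{\ell_n}\Big\}\Big(\sum_{q_n/\ell_n\le|\nu|\le4q_n\ell_n}|\widehat{v'}(\nu)|^2\Big)^{1/2}.
\end{equation}

\begin{prop}\label{prop_stab}
Given $M$, $K$ and $\kappa>0$, there is $\kappa_1>0$, and for every $t\ge3$ there is $\varepsilon>0$, such that the following holds for all $v$, $\beta$ and $q_*$. If $\Omega_t\le\kappa_1$, then the energies which are $(K,\varepsilon)$-flat at scale $q_*$ but lie outside $S_-(\beta)$ have measure at most $\kappa$.
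\end{prop}

Until the end of Section \ref{sec_count}, $C$ depends only on $M$ and $K$. We choose a large integer $R=R(M,K)$, then a large integer $j_0$, and then a small $\varepsilon$. Constants $C_R$ may depend on $R$. The symbol $o(1)$ denotes a bound which tends to $0$ as $j_0\to\infty$ with $M,K,R$ fixed.

Let $\eta_j=R^{-j}/q_*$. Fix a flat energy $E_0$, and let $I_0$ be the interval of length $\eta_0$ centered at $E_0$. We regard $E\in I_0$ as a uniformly distributed random variable. Divide $I_0$ into intervals of length $\eta_j$, and let $z_j$ be the point at height $\eta_j$ above the center of the one containing $E$. A subscript $j$ on $X,Y,\rho$ refers to the energy $z_j$, and $\|\cdot\|$ is the norm of $L^2(\rho_0\,d\theta)$.

\emph{Step $j$} is the passage from the base point $z_j$ to $z_{j+1}$. It corresponds to one of $R$ equally spaced values $\lambda_j$ with $\re\lambda_j=1/R$ and $|\im\lambda_j|\le1/2$. Let $q\le1/\eta_j<q'$ be consecutive denominators, and put
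\[
a_j=q\eta_j,\qquad a_j'=\frac1{q'\eta_j},\qquad d_j=\dist\big(q\im w(z_{j+1}),\pi\Z\big).
\]
The steps with the same $q$ form a \emph{run}. If the run starts at step $l$, then $a_l>1/R$. Let $l+s$ be its first step with $d_j\ge R^{-1/4}a_j$, where $s=\infty$ if there is none. For finite $s$ set
\begin{equation}\label{eq_d}
d:=d_{l+s}\ge R^{-1/4}a_{l+s}\ge R^{-s-5/4}.
\end{equation}
Step $j$ of this run \emph{fails} in each of the following cases.
\begin{description}
\item[Case 1] $j<l+s$.
\item[Case 2] $j\ge l+s$ and $a_j'>R^2d$.
\item[Case 3] $j\ge l+s$ and $d\le\delta_l$.
\item[Case 4] $\|G_{\lambda_j}X_j\|_{L^2(\rho_j)}>R^{3/4}\|X_j\|_{L^2(\rho_j)}$.
\end{description}
The thresholds $\delta_l$ are fixed in Lemma \ref{lem_phase} and do not depend on $E$. In Cases 1 and 2, $E$ is close to a gap of the $q$-periodic approximant. In Case 3 that gap may sweep across $E$ as the phase varies.

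Let $f_j$ be the number of failures among the steps $0,\dots,j-1$. Define $\tau$ by $(2R^2)^\tau=\sqrt2$, so that $2^{1/6}\le R^\tau\le2^{1/4}$, and let
\[
N_j=2^{-j}(2R^2)^{f_j}.
\]
We call $E$ \emph{alive at $j$} if $f_{j'}\le\tau j'$ for all $j_0\le j'\le j$. If so, and $j\ge j_0$, then $N_j\le2^{-j/2}$.

\begin{lemma}\label{lem_ind}
If $E$ is alive at $j$, then
\begin{gather}
\|Y_j\|\le N_j,\qquad\|X_j\|\le R^{-4}N_j,\label{eq_A}\\
\|Y_j\|_\infty\le2^{-\max(j,j_0)/20}.\label{eq_B}
\end{gather}
If $E$ is alive at all $j$, then $L_\beta(E)=0$.
\end{lemma}

\begin{lemma}\label{lem_count}
Consider finitely many intervals $I_0$ as above, with no point in more than two of them. The measures of the sets of $E\in I_0$ which are not alive at some $j$ add up to at most $o(1)+C_R\Omega_t$, provided $j_0\ge t$.
\end{lemma}

Every compact set of flat energies is covered by such a family of intervals. Hence the two lemmas and \eqref{eq_Z} prove Proposition \ref{prop_stab}, with $\kappa_1=\kappa/(2C_R)$.

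\section{Contraction -- proof of Lemma \ref{lem_ind}}\label{sec_contr}

For $j\le j_0$, the bounds \eqref{eq_A} and \eqref{eq_B} follow from repeated use of Lemma \ref{lem_change}, once $\varepsilon$ is small. Suppose that they hold up to index $j$. Let
\[
\cK=\{\re\lambda\ge\tfrac1{4R},\ |\lambda|\le2R^6\},\qquad\mathcal R_j=\bigcup_{j'\le j}(\re z_{j'}+i\eta_{j'}\cK).
\]
Sum the estimates of Lemma \ref{lem_change} along $z_0,\dots,z_j$. By \eqref{eq_B}, the Weyl function at any point of $\mathcal R_j$ is uniformly within hyperbolic distance $o(1)$ of the one at $z_0$. By Lemma \ref{lem_id} and $1\le\int\rho_0<K$,
\begin{equation}\label{eq_reg}
\rho=(1+o(1))\rho_0,\quad g=(\tfrac i2+o(1))\rho_0,\quad |w'|\le K,\quad\im w'\le-\tfrac14\qquad\text{on }\mathcal R_j .
\end{equation}
By the Thouless formula and \eqref{eq_Lk}, this gives $L_\beta(E)\le L_\beta(E+i\eta_j)\le K\eta_j$. So the last assertion of the lemma follows from the first.

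From now on let $j\ge j_0$, and let $E$ be alive at $j$. The base point is $z_j$, and we drop the index $j$ from $X,Y,N,\eta,a,a'$. Since $N\ge2^{-j}$, $q\ge q_*$ and $|\partial_\theta\log\rho_0|\le Mq_*$,
\begin{equation}\label{eq_k}
\|k\|_\infty\le CR^{-j}=o(N),\qquad\cS_q\rho_0\le Cq .
\end{equation}
Moreover,
\begin{equation}\label{eq_Xsup}
\|X_j\|_\infty+\|X_{j+1}\|_\infty=o(1).
\end{equation}
To see this, use \eqref{eq_W} with the value of $\lambda$ which corresponds to $z_0$. Then $b=o(1)$, $|\tilde\lambda|\le CR^j$ and $|W|\le\varepsilon R^{-j}$. Thus $(D+1)W=-v'+o(1)$, and $X=W+o(1)=o(1)$ uniformly. The same argument applies with base point $z_{j+1}$.

\subsection{Variation of the multiplier with the phase}
Let $l$ be the first step of the current run, and write $q=q_n$. If $l\ge j_0$, then $l\le\ell_n\le l\log R$.

\begin{lemma}\label{lem_phase}
Let $\psi$ be as in Lemma \ref{lem_id}, at energy $z_{j+1}$. Then $\|\cS_q\psi\|_\infty\le\delta_*/4$, where $\delta_*=o(1)$. If $l\ge j_0$, then also $\|\cS_q\psi\|_\infty\le\delta_l/4+Caa'$, where
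\begin{equation}\label{eq_delta}
\delta_l=C\int|v_l'|\,\rho_0+\frac{C_R}{l}.
\end{equation}
Here $v_l$ is a function, independent of $E_0$ and $E$, with $|\hat v_l|\le|\hat v|$ and with Fourier support in $q/\ell_n\le|\nu|\le4q\ell_n$.
\end{lemma}

For $l<j_0$ we set $\delta_l=\delta_*$.

\begin{proof}
By flatness and \eqref{eq_reg}, $\psi'=\frac{i}{2\eta_0}(P-TP)+o(1)\rho_0$. The first term telescopes as in the proof of \eqref{eq_chambers}. It contributes at most $K/(q'\eta_0)\le KR^{-j}$ to $\cS_q\psi$. The second term contributes $o(1)$, by the Denjoy--Koksma inequality.

Now let $l\ge j_0$, and let $g^\flat,\psi^\flat,\eta^\flat$ refer to $z_{\lfloor l/2\rfloor}$. Summing \eqref{eq_B} from $\lfloor l/2\rfloor$ on gives $|g-g^\flat|\le C_R2^{-l/40}\rho_0$. So replacing $\psi$ by $\psi^\flat$ costs at most $C_R/l$. By \eqref{eq_k}, replacing $\beta$ by its approximant $p/q$ in $\cS_q\psi^\flat$ costs at most $Cq/q'=Caa'$. It remains to estimate
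\[
\sum_{r=0}^{q-1}\psi^\flat(\theta+r/q)=\int_0^1(v'g^\flat)(\theta+x)\,\big(\{qx\}-\tfrac12\big)\,dx .
\]
Use the de la Vall\'ee Poussin means of orders $\lceil q/\ell_n\rceil$ and $\lceil q\ell_n\rceil$ to write $v=v_{\rm lo}+v_l+v_{\rm hi}$, where
\[
\|v_{\rm lo}'\|_\infty\le C,\qquad\|v_{\rm lo}''\|_\infty\le Cq/\ell_n,\qquad\|v_{\rm hi}\|_\infty\le C/(q\ell_n).
\]
By \eqref{eq_lip}, $\int|\partial_\theta g^\flat|\le C/\eta^\flat\le Cq/l$. For $v_{\rm lo}$, integrate by parts using the periodic primitive of the sawtooth, which is $O(1/q)$. For $v_{\rm hi}$, integrate by parts the other way, noting that $g^\flat$ times the sawtooth has total variation at most $Cq$. Both contributions are at most $C/l$. That of $v_l$ is at most $C\int|v_l'|\rho_0$.
\end{proof}

\begin{lemma}\label{lem_solve}
Suppose that step $j$ is in none of Cases 1--3, and let $\lambda=\lambda_j$. Then for $F\in\mathcal C^1(\T)$,
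\[
\|F\|\le\frac Cd\Big(a\,\|(D+\tilde\lambda)F\|+a'\,\|\eta F'\|\Big),
\]
and the same holds for the supremum norm.
\end{lemma}

\begin{proof}
Let $f=(D+\tilde\lambda)F$, so that $F=(kf+UF)/(1+k\tilde\lambda)$. By \eqref{eq_tl}, $\re\tilde\lambda>0$. Iterating $q$ times and using \eqref{eq_mult}, we get
\[
|F-\cM\,T^qF|\le\cS_q(k|f|),\qquad\cM=\frac{\chi}{T^q\chi}\exp(-2\cS_qT\log m_\lambda),\qquad|\cM|\le1 .
\]
By \eqref{eq_k} and the Cauchy--Schwarz inequality, $\|\cS_q(k|f|)\|\le Ca\|f\|$. Shifts by at most $1/q'$ change $\rho_0$ by a bounded factor, so $\|F-T^qF\|\le Ca'\|\eta F'\|$. Both estimates also hold in the supremum norm. It remains to show that $|1-\cM|\ge d/C$.

By \eqref{eq_conv} and \eqref{eq_Xsup}, $\eta\,\partial_\theta\log\chi=o(1)$. Together with \eqref{eq_chambers} this gives
\[
\arg\cM=-2q\im w(z_{j+1})-2\im\cS_q\psi+o(1)a' .
\]
Here $a'\le R^2d$. By \eqref{eq_reg} and \eqref{eq_d}, $|d_j-d|\le Cq\eta_{l+s+1}\le CR^{-3/4}d$. Finally, $\|\cS_q\psi\|_\infty\le d/2$ by Lemma \ref{lem_phase}. Indeed, if $a>R^{-3}$, then $d\ge R^{-4}>\delta_*$. If $a\le R^{-3}$, then $Caa'\le Cd/R$, while $\delta_l<d$. Hence $\dist(\arg\cM,2\pi\Z)\ge d/2$.
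\end{proof}

\subsection{The derivative in the phase}
Let $\cK_1=\{\re\lambda\ge\frac1{2R},\ |\lambda|\le2\}$. By \eqref{eq_b}, \eqref{eq_b2}, \eqref{eq_k} and $\|b\|_\infty=o(1)$,
\begin{equation}\label{eq_bL2}
\|b_\lambda\|\le C_RN,\quad\|e_\lambda\|=o(N)\quad\text{on }\cK,\qquad\quad\|b_\lambda\|\le CRN\quad\text{on }\cK_1 .
\end{equation}
The key point is that the term of \eqref{eq_W2} which is linear in $b$ is much smaller than this suggests:
\begin{equation}\label{eq_key}
\|G_\lambda(v'\,Ub_\lambda)\|\le CR^{-4}N,\qquad\lambda\in\cK_1 .
\end{equation}
Let $\Lambda\in\cK$ correspond to $z_{j-6}$, so that $\re\Lambda=R^6$. Apply \eqref{eq_bL2} at the six preceding steps, noting that $N_{j-r}\le2^rN$. The triangle inequality gives $\|b_\Lambda\|\le CRN$, and hence $\|Ub_\Lambda\|\le CRN$. Write
\[
b_\lambda=\frac{\lambda-1}{\Lambda-1}\,b_\Lambda+\Theta .
\]
The first term contributes at most $CR\cdot R^{-6}\cdot RN$ to \eqref{eq_key}. In $\Theta$ the constant terms of \eqref{eq_b} cancel, so $\|\Theta\|+\|D\Theta\|+\|U\Theta\|\le C_RN$. With $\tilde P=R^{-j}P$, flatness and \eqref{eq_reg} give $v'=k^{-1}(\tilde P-T\tilde P)+o(1)$. Therefore
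\[
v'\,U\Theta=D(\tilde P\Theta)-\tilde P\,D\Theta+o(1)\,U\Theta .
\]
Since $\tilde P=o(1)$ and $G_\lambda D=1-\lambda G_\lambda$, this contributes $o(N)$. Thus \eqref{eq_key} holds.

Now \eqref{eq_W2}, \eqref{eq_tl} and \eqref{eq_A} give, on $\cK_1$,
\begin{equation}\label{eq_WL2}
\|W\|\le C\|G_\lambda X\|+CR^{-4}N\le CR^{-3}N .
\end{equation}
By \eqref{eq_conv}, $\|X_{j+1}\|\le CR^{-4}N$ always, and $\|X_{j+1}\|\le CR^{-4-1/4}N$ outside Case 4. Since $N_{j+1}$ is $R^2N$ after a failure and $N/2$ otherwise, $\|X_{j+1}\|\le R^{-4}N_{j+1}$ for large $R$.

\subsection{The derivative in the energy}
By \eqref{eq_conv}, \eqref{eq_bL2} and Cauchy's estimate, we always have $\|Y_{j+1}\|\le CRN\le R^2N$. Suppose that step $j$ does not fail. Put $F=2b-(\lambda-1)Y$ and $\dot F=\partial_\lambda F=2\partial_\lambda b-Y$. By \eqref{eq_b},
\[
(D+\lambda)F=-(\lambda-1)^2Y+2e_\lambda,\qquad(D+\lambda)\dot F=-F-2(\lambda-1)Y+2\partial_\lambda e_\lambda .
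\]
By \eqref{eq_conv} and \eqref{eq_WL2}, $\|\eta\,\partial_\theta b\|\le CR^{-3}N$ on $\cK_1$. Cauchy's estimate at $\lambda=1$ and at $\lambda=\lambda_j$ shows that $\|\eta\,\partial_\theta F\|+\|\eta\,\partial_\theta\dot F\|\le CR^{-2}N$ at $\lambda_j$. We have $a/d\le R^{1/4}$, $a'/d\le R^2$ and $\tilde\lambda=\lambda+o(1)$. So Lemma \ref{lem_solve} gives first $\|F\|\le CR^{1/4}N$, and then $\|\dot F\|\le CR^{1/2}N$. Hence $\|Y_{j+1}\|\le CR^{-1/2}N\le N/2$. This proves \eqref{eq_A} at $j+1$.

\subsection{The uniform bound}
Let $E$ be alive at $j+1$. If $\max(a,a')\ge R^{-3\tau(j+1)-3}$, apply Lemma \ref{lem_sup} at $z_{j+1}$ with the denominator $q$ or $q'$. It gives
\[
\|Y_{j+1}\|_\infty^4\le C_RR^{3\tau j}N_{j+1}^2\le C_R2^{-j/4}.
\]
Otherwise $j-l>3\tau(j+1)+2$, while at most $\tau(j+1)$ of the steps $l,\dots,j$ fail. Then $s\le\tau(j+1)$ and $d>\delta_l$, and $a'\le d$ by \eqref{eq_d}. So Lemma \ref{lem_solve} applies. Use it in the supremum norm for $\partial_\lambda b$, together with \eqref{eq_W} and the bound $\|\eta\,\partial_\theta\partial_\lambda b\|_\infty\le C_R$, which follows from \eqref{eq_conv} and Cauchy's estimate. We obtain
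\[
\|Y_{j+1}\|_\infty\le C_R(a+a')/d\le C_RR^{-2\tau j}\le C_R2^{-j/3}.
\]
In both cases \eqref{eq_B} holds at $j+1$ if $j_0$ is large. This completes the proof of Lemma \ref{lem_ind}. \qed

\section{Counting failures -- proof of Lemma \ref{lem_count}}\label{sec_count}

We count only those steps $j$ at which $E$ is alive, so that \eqref{eq_reg} is available.

\emph{Cases 1 and 4.} Condition on $z_j$. By \eqref{eq_reg}, the $R$ possible values of $q\im w(z_{j+1})$ are $a_j/(4R)$-separated and lie in an interval of length $K$. So Case 1 has conditional probability at most $CR^{-1/4}$. The resolvent identity gives $\|G_{\lambda_j}X\|\le2\|G_\lambda X\|$ in $L^2(\rho_j)$ when $\re\lambda=1/R$ and $|\lambda-\lambda_j|\le1/R$. By Lemma \ref{lem_id}(i), the sum of $\|G_{\lambda_j}X\|^2$ over the $R$ values of $\lambda_j$ is then at most $CR^2\|X\|^2$. So Case 4 has conditional probability at most $CR^{-1/2}$.

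Let $n_j$ count the steps before $j$ which are in Case 1 or 4. It follows that $\mathbb E\,e^{n_j}\le\exp(CR^{-1/4}j)$. As $\tau\asymp1/\log R$, for large $R$ we get
\[
\mathbb P\big(n_j>\tau j/4\text{ for some }j\ge j_0\big)\le\sum_{j\ge j_0}e^{-\tau j/8}=o(1).
\]

\emph{Case 2.} By \eqref{eq_d}, this requires $R^{3/4-s}<a_j'<1$. So it occurs at most $s$ times in a run, after the $s$ steps in Case 1. Hence at most $n_j$ of the steps before $j$ are in Case 2.

\emph{Case 3.} Call a run \emph{bad} if Case 3 occurs in it. We claim that the run starting at $l$ is bad with probability at most $C_R\delta_l$. We may assume $\delta_l<1/R$, and we condition on $z_l$. Let $r>l$ be the first index with $q\eta_r\le\delta_l$. If the run is bad, then $q\eta_{l+s+1}\le d\le\delta_l$, so $r\le l+s+1$. Consider the function $\phi(E)=q\im w(E+i\eta_r)$, which decreases on all of $\R$. At the energies in question, \eqref{eq_reg} gives
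\[
\phi'\le-q/4,\qquad\dist(\phi,\pi\Z)\le C\delta_l,\qquad|\phi-q\im w(z_l)|\le C .
\]
Their measure is therefore at most $C\delta_l/q\le CR\delta_l\eta_l$. This proves the claim.

Let block $0$ be $[0,j_0)$, and let block $p\ge1$ be $[2^{p-1}j_0,2^pj_0)$. Let $Z_p$ be the total length of the bad runs which start in block $p$, and put $x_p=\tau2^pj_0/8$. Suppose that $Z_p\le x_p$ for all $p$ and $n_j\le\tau j/4$ for all $j\ge j_0$. Then at most $\tau j/2$ of the steps before any $j\ge j_0$ are in Case 3, and $E$ stays alive forever. By Markov's inequality for $\min(1,Z_p/x_p)$,
\[
\mathbb P(Z_p>x_p)\le C_R\sum\min\{1,\text{length}/x_p\}\,\delta_l ,
\]
where the sum is over the runs starting in block $p$. The weights in this sum add up to at most $C_R$. For $p\ge1$, each is at most $C_R$ times the weight of the corresponding $q_n$ in $\Omega_t$. The term $\delta_*$ and the terms $C_R/l$ from \eqref{eq_delta} thus contribute $o(1)$ in total.

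Finally, multiply by $\eta_0$ and sum over the intervals $I_0$. By \eqref{eq_reg} and Harnack's inequality, for every $\theta$,
\[
\sum_{I_0}\eta_0\,\rho_0(\theta)\le C\int_\R\im g(\theta,E+i\eta_0)\,dE=C\pi .
\]
Hence $\sum\eta_0\le C$ and $\sum\eta_0\int|v_l'|\rho_0\le C\|v_l'\|_{L^2}$. This proves Lemma \ref{lem_count}, and with it Proposition \ref{prop_stab}. \qed

\section{Flat energies}\label{sec_flat}

In this section $o(1)$ refers to $\eta\to0$. We can write $v'=f+o(1)$ uniformly, with $\|f\|_\infty\le M$ and $\|f'\|_\infty\le1/\eta$. So \eqref{eq_lip} gives, for $0<s\le1$ and uniformly in $\theta$,
\begin{equation}\label{eq_diffq}
X(\theta)=\frac{m(\theta+s\eta)-m(\theta)}{s\,y(\theta)}+O(s)+o(1).
\end{equation}

\subsection{Irrational frequencies}
We use the following results of Kotani theory \cite{S,Ko}; see also \cite{D}.

\begin{fact}\label{fact_kotani}
Let $\alpha$ be irrational. For a.e. $E\in S_-(\alpha)$ and a.e. $\theta$, the function $m$ has a nontangential limit $m_*(\theta)$ at $E$ with $\im m_*>0$, and $g$ has the limit $\frac i2\rho_*$, where $\rho_*=1/\im m_*$. Moreover $2\pi N_\alpha'(E)=\int\rho_*<\infty$ for a.e. $E\in S_-(\alpha)$.
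\end{fact}

\begin{lemma}\label{lem_irr}
Let $\beta=\alpha$ be irrational. For a.e. $E\in S_-(\alpha)$ there is $K(E)$ such that, for every $\varepsilon>0$, the energy $E$ is $(K(E),\varepsilon)$-flat at all sufficiently large scales $q_*$.
\end{lemma}

\begin{proof}
Let $\eta=1/q_*\to0$. By \eqref{eq_Lk} and the Thouless formula, for a.e. $E\in S_-(\alpha)$,
\[
\int\frac1y=\frac1\eta\int\frac k{1+k}\le\frac{2L_\alpha(E+i\eta)}\eta\to2\pi N_\alpha'(E)=\int\rho_* .
\]
By the lemmas of Fatou and Scheff\'e, $1/y\to\rho_*$ in $L^1$. By \eqref{eq_lip}, $\eta/y(\theta)\le e^M\int_\theta^{\theta+\eta}1/y$, which tends to $0$ uniformly. So $\rho\to\rho_*$ in $L^1$ as well.

Cauchy's estimate shows that $Y\to0$ a.e., and \eqref{eq_diffq} shows that $X\to0$ in measure. Both functions are bounded, so $\int(|X|^2+|Y|^2)\rho\to0$. Lemma \ref{lem_sup} now gives $\|X\|_\infty+\|Y\|_\infty\to0$. By Lemma \ref{lem_id}, it follows that $\int v'\rho_*=0$.

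Take $P=G^+v'$, so that $v'-k^{-1}(P-TP)=P$. The operator $G^+$ is a contraction of $\mathcal C(\T)$ and of $L^1(\rho\,d\theta)$. For continuous $\xi$ we have $G^+((\xi-T\xi)/\rho)=\eta(\xi-G^+\xi)$. The functions $\xi-T\xi$ approximate $v'\rho_*$ in $L^1$, so $\int|P|\rho\to0$. By Lemma \ref{lem_sup}, $\|P\|_\infty\to0$. Thus $K(E)=1+\int\rho_*$ works.
\end{proof}

\subsection{Rational frequencies}
Let $\alpha=p/q$ and $\beta=\alpha+h$, with $h\ne0$ small. Then $q$ is a denominator of $\beta$. Let $q_*=1/\eta$ be the next one, so that $q|h|\le\eta\le2q|h|$.

\begin{lemma}\label{lem_rat}
Every sequence of such frequencies $\beta\to\alpha$ has a subsequence with the following property. For a.e. $E\in S_-(\alpha)$ there is $K(E)$ such that, for every $\varepsilon>0$, the energy $E$ is eventually $(K(E),\varepsilon)$-flat for $\beta$ at scale $q_*$.
\end{lemma}

\begin{proof}
Let $m_*$ be the continuous function from Lemma \ref{lem_adiab}, and put $\rho_*=1/\im m_*$. For an integer $t\ge2$ consider the phases $\theta_0=r\eta/t$, $0\le r\le2t$. Let $\varphi$ solve $H_{\beta,\theta_0}\varphi=E\varphi$, with $\varphi_1/\varphi_0=m_*(\theta_0)$ and $\im\varphi_1\bar\varphi_0=1$. By Lemma \ref{lem_adiab} we may pass to a subsequence along which, for a.e. $E$ and all $t$ and $r$,
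\[
\varphi_{n+1}/\varphi_n=m_*(\theta_0+n\beta)+o(1),\qquad0\le n\le t/\eta .
\]
Then $|\varphi_n|\asymp1$. Also $\varphi_{n+q}^2=(\zeta+o(1))\varphi_n^2$, where $\zeta$ is the squared Floquet multiplier of $H_{\alpha,\theta_0+n\beta}$. It is unimodular and continuous in the phase, and it equals $1$ at only finitely many phases. Summing geometric series over long blocks of fixed length, we see that all partial sums of $\eta\varphi_n^2$ over $n\le t/\eta$ are $o(1)$.

Let $|\lambda-1|\le1/2$. Write the Weyl solution at $E+i\eta\lambda$ as $c_n\varphi+c_n'\bar\varphi$ on the sites $n$ and $n+1$. By variation of constants, $(c_n,c_n')$ evolves by the matrices
\[
I+\frac{\eta\lambda}2\begin{pmatrix}|\varphi_n|^2&\bar\varphi_n^2\\-\varphi_n^2&-|\varphi_n|^2\end{pmatrix}.
\]
Since $\im m_\lambda>0$, we have $|c_0'|<|c_0|$. By Lemma \ref{lem_av}, $|c_n'/c_n|\le e^{-ct}+o(1)$ for $t/(2\eta)\le n\le t/\eta$, where $c=c(E)>0$. The corresponding phases $\theta_0+n\beta$, for all $r$, are $\eta/t$-dense in $\T$. Also $m_\lambda$ is $2M/\eta$-Lipschitz in the hyperbolic metric. As $t$ is arbitrary, $m_\lambda\to m_*$ uniformly in $\theta$ and $\lambda$.

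Thus $\rho\to\rho_*$ uniformly. Cauchy's estimate and \eqref{eq_diffq} give $\|X\|_\infty+\|Y\|_\infty\to0$, and then $\int v'\rho_*=0$ as before. Let $f$ be a Fej\'er mean of $v'\rho_*$ of high order, and put
\[
P=\eta\sum_{\nu\ne0}\frac{\hat f(\nu)e^{2\pi i\nu\theta}}{1-e^{-2\pi i\nu\beta}} .
\]
Then $k^{-1}(P-TP)=f/\rho$, which is eventually within $\varepsilon$ of $v'$. Up to $o(1)$, the function $P$ is $\eta/h$ times the mean-zero primitive of $\frac1q\sum_{r<q}f(\cdot+r/q)$. So $K(E)=1+2qM\|\rho_*\|_\infty$ works.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{sec_main}

\subsection{The intersection spectrum}
We first show that $\Omega_t\to0$ as $t\to\infty$, uniformly in $\beta$ and $q_*$. Since $q_{n+2}\ge2q_n$, the weights of the terms with $2^r\le\ell_n<2^{r+1}$ add up to at most an absolute constant. These terms involve only frequencies with $2^{r-1}\le\log(|\nu|/q_*)<2^{r+2}$. Let $\gamma_r$ be the $\ell^2$ norm of $\widehat{v'}$ over this range. Each $\nu$ lies in at most three ranges, and $\sum_{|\nu|\ge1/x}|\widehat{v'}(\nu)|^2\le C\omega(x)^2$. By the Cauchy--Schwarz inequality,
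\[
\sum_{2^p<r\le2^{p+1}}\gamma_r\le C\,2^{p/2}\,\omega\big(\exp(-2^{2^p})\big).
\]
So $\Omega_t$ is bounded by a tail of the series \eqref{eq_cond2}.

Let $\beta\to\alpha$ along a sequence. By \eqref{eq_Z} and \eqref{eq_L1}, $|S_-(\beta)\setminus S_-(\alpha)|\to0$. For the other difference it suffices to argue along a subsequence. Given $\kappa>0$, choose $K$ so that $K(E)\le K$ in Lemma \ref{lem_irr} or Lemma \ref{lem_rat}, outside a set of measure $\kappa$. Take $\kappa_1$ from Proposition \ref{prop_stab}, then $t$ with $\Omega_t\le\kappa_1$, and then $\varepsilon$.

Eventually, all of $S_-(\alpha)$ except a set of measure $2\kappa$ is $(K,\varepsilon)$-flat for $\beta$ at a common scale. For rational $\alpha$ this follows from Lemma \ref{lem_rat}. For irrational $\alpha$, Lemma \ref{lem_irr} gives a scale $q_*$ and a compact set of flat energies for $\alpha$ of this size. Flatness at a fixed scale is an open condition in $(E,\beta)$, and $q_*$ is a denominator of all nearby $\beta$. In both cases, Proposition \ref{prop_stab} yields $|S_-(\alpha)\setminus S_-(\beta)|\le3\kappa$ eventually. This proves (i).

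\subsection{The union spectrum}
Let $\alpha$ be irrational. Hausdorff continuity gives $|S_+(\beta)\setminus S_+(\alpha)|\to0$. By (i) and $S_-\subset S_+$, it remains to show that the set of $E\in S_+(\alpha)\setminus S_+(\beta)$ with $L:=L_\alpha(E)>0$ has measure tending to $0$.

Let $\epsilon=10^{-4}$. By \cite{Fu}, $\limsup_t\frac1t\sup_\theta\log\|A_t(\theta)\|\le L$ at frequency $\alpha$. A strict bound for one value of $t$ persists for nearby $\beta$. So after discarding a set of arbitrarily small measure, we have a constant $K$ with $L\ge1/K$ and $\|A_t(\theta)\|\le Ke^{(1+\epsilon)Lt}$, for all $t$, $\theta$ and $|\beta-\alpha|<1/K$. By \eqref{eq_L1}, we may also assume $L_\beta(E)\ge(1-\epsilon)L$, at the cost of a set of measure $o(1)$. Call the remaining energies \emph{good}.

Let $E$ be good and $x>0$ small. Choose $t$ with $e^{Lt}\asymp x^{-2}$, and $\theta_1$ with $\|A_t(\theta_1)\|\ge e^{(1-\epsilon)Lt}$. A change of the potential by at most $\delta$ changes this matrix by at most $Ke^{(1+\epsilon)Lt}(e^{Kt\delta}-1)$. Therefore, as $x\to0$,
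\begin{equation}\label{eq_barrier}
\begin{gathered}
\|A_t(\theta_1)\|\ge x^{-3/2},\text{ and a change of the potential by at most }x^{5\epsilon}\\
\text{changes }A_t(\theta_1)\text{ by }o(\|A_t(\theta_1)\|).
\end{gathered}
\end{equation}

Suppose that $E\in S_+(\alpha)$ is good and $\gamma:=\dist(E,S_+(\beta))>0$. Note that $\gamma\le C|\beta-\alpha|^{1/2}$. Let $u$ be the solution decaying at $-\infty$, with $u_0^2+u_{-1}^2=1$. Applying $H_{\beta,\theta}-E$ to its restriction to $n<0$, we see that this restriction has norm at most $1/\gamma$. The direction of $(u_0,u_{-1})$ is continuous in $\theta$. Let $\phi:\R\to\R$ be a lift of its angle, with $\phi(\theta+1)=\phi(\theta)+\pi\nu$. The one-step transfer matrix turns this direction by an angle $\vartheta(\theta)\in(-\frac\pi2,\frac{3\pi}2)$, which is a Lipschitz function of the direction and of $v(\theta)$. By invariance,
\begin{equation}\label{eq_lift}
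\vartheta(\theta)=\phi(\theta+\beta)-\phi(\theta)+\pi\nu'
\end{equation}
for a fixed integer $\nu'$. By oscillation theory, $1-N_\beta(E)=\nu\beta+\nu'$. Thus each value of $\nu$ occurs in at most two components of $\R\setminus S_+(\beta)$.

Let $q\le4\gamma^{-6\epsilon}<q'$ be consecutive denominators of $\beta$. Since $\alpha$ is irrational, $q\to\infty$ as $\beta\to\alpha$, uniformly in $E$.

\emph{First suppose that $q'\le\gamma^{-1/5}$.} Use \eqref{eq_barrier} with $x=\gamma$. For $|\theta-\theta_1|\le\gamma^{6\epsilon}$, the matrix $A_t(\theta)^{-1}$ stretches the direction $\phi(\theta+t\beta)$ by at most $C/\gamma$. So this direction is close to the one most contracted by $A_t(\theta_1)^{-1}$. Hence $\phi$ oscillates by at most $1$ on an interval of length $\gamma^{6\epsilon}$. The first $q'$ translates of this interval by $\beta$ cover $\T$, and by \eqref{eq_lift} the oscillation of $\phi$ on each is at most $Cq'$. Therefore $|\nu|\le C\gamma^{-2/5}$. It follows that the energies of this kind with $\gamma\in[x/2,x]$ have measure at most $Cx^{3/5}$. The sum over dyadic $x\le C|\beta-\alpha|^{1/2}$ tends to $0$.

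\emph{Now suppose that $q'>\gamma^{-1/5}$.} Let $r=p/q$ be the approximant of $\beta$, and note that $\gamma^{-1/10}\ge q^{50}$. Hausdorff continuity gives $\dist(E,S_+(r))\le q^{-4}$. Use \eqref{eq_barrier} with $x=q^{-3}$. It shows that at good energies every $H_{r,\theta}$ has a transfer matrix of norm at least $q^4$. A normalized Bloch wave then has current at most $Cq^{-4}$. So, by Fact \ref{fact_floquet}, the good energies within $q^{-4}$ of $\sigma(r,\theta)$ have measure at most $Cq^{-3}$.

For each band index $i$, let $\theta_i^-$ minimize the lower edge of the $i$th band, and let $\theta_i^+$ maximize its upper edge. Discard the good energies within $q^{-4}$ of one of the $2q$ spectra $\sigma(r,\theta_i^\pm)$. Their measure is at most $Cq^{-2}$, and the sum over the relevant $q$ tends to $0$. We claim that no energy is left. A remaining $E$ would, for some $i$, lie above the $i$th band at $\theta_i^-$ and below it at $\theta_i^+$, at distance at least $q^{-4}$ from both spectra.

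Let $|\theta-\theta_i^\pm|\le1/q'$. Let $\tilde H$ have the potential of $H_{\beta,\theta}$ on $|n|\le\gamma^{-1/10}$ and that of $H_{r,\theta_i^\pm}$ elsewhere. Then $\|\tilde H-H_{r,\theta_i^\pm}\|\le Cq^{-50}$. For these three operators, take the solutions decaying at $-\infty$, normalized at a site $n\in[0,q]$. The Wronskian of two of them is a sum, over the sites to the left, of their product times the difference of the potentials. For $\tilde H$ and $H_{r,\theta_i^\pm}$ it is $O(q^{-42})$. For $\tilde H$ and $H_{\beta,\theta}$ it is $O(\gamma^{-2}\exp(-c\gamma^{-1/20}))$, by the Combes--Thomas estimate. So the directions for $H_{\beta,\theta}$ and $H_{r,\theta_i^\pm}$ differ by $O(q^{-2})$ at all these sites. In particular $\phi(\theta_i^\pm+q\beta-p)=\phi(\theta_i^\pm)+o(1)$.

Now sum \eqref{eq_lift} over $q$ consecutive sites. The total rotation of the decaying solution of $H_{r,\theta_i^\pm}$ over one period is found to be $\pi(\nu p+\nu'q)+o(1)$, for both signs. But this rotation is $\pi$ times the number of bands above $E$, which is different at the two phases. This contradiction proves (ii). \qed

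\section{Proof of Theorem \ref{thm_sharp}}\label{sec_sharp}

In this section the potential is included in the notation. For rational $r$ with bands $B_i(\theta)$, put $s(v,r)=\sum_i|\bigcap_\theta B_i(\theta)|$. We first show that a loss in this quantity is passed on to a denominator which is only polynomially larger.

\begin{lemma}\label{lem_kill}
Let $r$ have a large prime denominator $Q$, and let $\|f\|_\infty+\|f'\|_\infty\le1/2$. There is a real trigonometric polynomial $\xi$ of degree less than $Q$, with $\|\xi\|_\infty\le Q^{-4}$, which has the following property. If $r'$ has denominator $Q'\in[Q^{100},Q^{200}]$, $|r'-r|\le1/Q'$ and $\|v-f-\xi\|_\infty\le2/Q'$, then
\[
|\sigma(v,r',\theta)|\le s(f+\xi,r)+C/Q\qquad\text{for all }\theta .
\]
\end{lemma}

\begin{proof}
Let $\xi$ be the stationary real Gaussian process with covariance $Q^{-11}\sum_{|\nu|<Q/2}e^{2\pi i\nu x}$. Then $\|\xi\|_\infty\le Q^{-4}$ with probability close to $1$. For each $\theta$, the values $\xi(\theta+n/Q)$, $0\le n<Q$, are independent, with density at most $Q^5$. By Minami's estimate \cite{Mi,GV}, a Hermitian $Q\times Q$ matrix with such a diagonal perturbation has two eigenvalues in an interval $I$ with probability at most $C(Q^6|I|)^2$. Apply this to the periodic and antiperiodic problems, and put $\gamma=Q^{-15}$. It follows that we can choose $\xi$ so that all $Q-1$ gaps of $\sigma(f+\xi,r,\theta)$ have length at least $2\gamma$, except for a set of phases of measure at most $Q^{-2}$.

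The gap midpoints $\mu_i(\theta)$ are $1$-Lipschitz. Remove from $\R$ their values on the exceptional phases, the sets $\bigcap_\theta B_i(\theta)$, and the $\gamma$-neighborhoods of the largest lower edge and of the smallest upper edge of each band. The removed set has measure at most $s(f+\xi,r)+2/Q$. For every other $E$ there is a phase $\theta_1$ with $\dist(E,\sigma(f+\xi,r,\theta_1))\ge\gamma$. This is clear if $E$ is a value of some $\mu_i$. Otherwise $\mu_{i-1}<E<\mu_i$ for some $i$ and all phases, where $\mu_0=-\infty$ and $\mu_Q=\infty$. Then we take a phase at which the lower edge of $B_i$ is largest, or the upper edge is smallest.

Every orbit of $r'$ passes within $1/Q'$ of $\theta_1$. On the $Q^{16}$ sites to either side, the two potentials differ by at most $\gamma/2$. By the Combes--Thomas estimate, a normalized Bloch wave of $H_{v,r',\theta}$ at $E$ is at most $e^{-cQ}$ at the central site, and so is its current. By Fact \ref{fact_floquet}, such energies fill measure at most $2\pi Q'e^{-cQ}$ of $\sigma(v,r',\theta)$.
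\end{proof}

\subsection{Choice of scales}
For irrational $\alpha$ with denominators $q_n$, let
\[
\mathsf w(Q)=\sum_{n:\ |\log(q_n/Q)|\le2\log\log Q}\min\Big\{1,\frac{1+\log(q_{n+1}/q_n)}{\log Q}\Big\}.
\]
For rational $\alpha$ let $\mathsf w=0$. The average of this sum over $\log Q\in[x,2x]$ is $O(x^{-1}\log x)$, even if $2\log\log Q$ is replaced by $3\log\log Q$. By Bertrand's postulate we can therefore choose large primes $Q_j$ with
\[
Q_j^{100}\le Q_{j+1}\le Q_j^{200},\qquad\mathsf w(Q_j)\le(\log Q_j)^{-1/2}.
\]
Group $p$ consists of the indices $2^p\le j<2^{p+1}$. Put $D_p=Q_{2^{p+1}}$. Let $H_p=\omega(1/D_p)-\omega(1/D_{p+1})$ if this difference is at least $2^{-p}$, and $H_p=0$ otherwise. Since \eqref{eq_cond2} fails, summation by parts gives $\sum2^{p/2}H_p=\infty$. Choose $\epsilon_p\le1/10$ decreasing to $0$ so slowly that $\sum\epsilon_p2^{p/2}H_p=\infty$. For $j$ in group $p$ let $c_j=\epsilon_p2^{-p/2}H_p$. Then $\sum c_j=\infty$.

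\subsection{The potential}
We use only the groups $p\ge p_1$, with $p_1$ large. Given signs $\varsigma_j$, define within each group $F_{2^p}=0$ and
\begin{equation}\label{eq_F}
F_{j+1}=F_j+\varsigma_j\,\epsilon_p2^{-p/2}(1-F_j^2)\cos2\pi Q_j\theta .
\end{equation}
By induction, $|F_j|\le1$ and $\deg F_j\le2Q_{j-1}$. The increments are orthogonal, so $\int F_j^2\le\epsilon_p^2$. The potential will be
\[
v=\sum_j(\varsigma_jh_j+\xi_j),\qquad h_j=c_j(1-F_j^2)\,\frac{\sin2\pi Q_j\theta}{2\pi Q_j},
\]
where $\deg\xi_j<Q_j$ and $\|\xi_j\|_\infty\le Q_j^{-4}$. We first check two properties which hold for every choice of the $\varsigma_j$ and $\xi_j$.

\emph{Regularity.} The sum of the $\xi_j$ is $\mathcal C^2$. By \eqref{eq_F} and Bernstein's inequality, the sum of $\varsigma_jh_j'$ over group $p$ has degree at most $D_p$ and is bounded by $2H_p$. So its modulus of continuity is at most $CH_p\min(1,D_pt)$. The groups with $D_pt\ge1$ contribute at most $C\omega(t)$, by telescoping. Among the other groups with $H_p\ne0$ the last one dominates, since $H_p\ge2^{-p}$ and $D_{p-1}\le\sqrt{D_p}$. It contributes at most $C\omega(1/D_p)D_pt\le C\omega(t)$, by concavity. Thus $v\in\mathcal C^{1,\omega}$. Moreover, the $\mathcal C^1$ norms of $v$ and of its partial sums tend to $0$ as $p_1\to\infty$.

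\emph{The set $S_-(v,\alpha)$ is large.} If $\alpha$ is rational with denominator $q$, then $|S_-(v,\alpha)|\ge4-2q\|v\|_\infty$. If $\alpha$ is irrational, take $\kappa_1$ and $\varepsilon$ from Proposition \ref{prop_stab} for $M=1$, $K=4$, $\kappa=1/2$ and $t=3$. For the zero potential, every $E\in[-1.9,1.9]$ is $(4,\varepsilon)$-flat at one large scale $q_*$, with $P=0$. This persists when $v$ is small in $\mathcal C^1$. The quantity $\Omega_3$ is a seminorm in $v$, and $h_j$ has Fourier support in $Q_j/2\le|\nu|\le2Q_j$. For large $p_1$ we thus have
\[
\Omega_3\le C\sum_j\big(\mathsf w(Q_j)+Q_j^{-3}\log Q_j\big)\le\kappa_1 .
\]
In both cases $|S_-(v,\alpha)|>3$ once $p_1$ is large.

\subsection{Choice of the signs}
Let $v_j$ be the partial sum of $v$ up to index $j$. At stage $j$ we choose a fraction $r_j$ with denominator $Q_j$, then the sign $\varsigma_j$, and then $\xi_j$ by Lemma \ref{lem_kill} with $f=v_{j-1}+\varsigma_jh_j$. Put $s_j=s(v_j,r_j)$. We claim that if $|r_j-r_{j-1}|\le1/Q_j$ and $j$ is in group $p$, then for one of the two signs
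\begin{equation}\label{eq_drop}
s_j\le s_{j-1}+\frac C{Q_{j-1}}-\frac{c_j}{4\pi}\Big(\frac{s_j}{2\pi}-\epsilon_p^2\Big).
\end{equation}

Write $Q=Q_j$ and $\Delta=c_j/(2\pi Q)$. The function $h_j$ vanishes on the orbit of $0$, and equals $\Delta(1-F_j^2)$ on the orbit of $1/(4Q)$. Let $B_i^0$ and $B_i^\pm$ be the bands of $v_{j-1}\pm h_j$ at these two phases. Let $2\Delta_i$ be the midpoint of $B_i^+$ minus the midpoint of $B_i^-$. By the min-max principle, $0\le\Delta_i\le\Delta$. Taking traces gives $\sum_i(\Delta-\Delta_i)=\Delta Q\int F_j^2\le\Delta Q\epsilon_p^2$.

For each $i$, at least one of $B_i^\pm$ has its midpoint at distance at least $\Delta_i$ from that of $B_i^0$. For that sign, using $|B_i^0|\le2\pi/Q$,
\[
\frac{|B_i^0|+|B_i^\pm|}2-|B_i^0\cap B_i^\pm|\ge\min\Big\{\Delta_i,\frac{|B_i^0|}2\Big\}\ge\frac{\Delta Q}{2\pi}|B_i^0|-(\Delta-\Delta_i).
\]
The left side is non-negative for both signs. So for one fixed sign its sum over $i$ is at least $\frac{c_j}{4\pi}\big(\frac1{2\pi}\sum|B_i^0|-\epsilon_p^2\big)$. By Lemma \ref{lem_kill} at the previous stage, $\sum|B_i^0|$ and $\sum|B_i^\pm|$ are at most $s_{j-1}+C/Q_{j-1}$. Adding $\xi_j$ moves each band edge by at most $Q^{-4}$, so $s_j\le\sum|B_i^0\cap B_i^\pm|+2Q^{-3}$. Together these give \eqref{eq_drop}.

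Now start at an index $j$, in group $p_*$ say, with $|r_j-\alpha|\le1/Q_j$ and an arbitrary sign. Continue so that \eqref{eq_drop} holds at each later stage. Since $\sum c_j=\infty$, we reach an index $j$ with $s_j<\epsilon_{p_*}$. At this point record a fraction $r'$ with denominator $Q_{j+1}$ and $|r'-r_j|\le1/Q_{j+1}$, and start afresh near $\alpha$ at index $j+1$.

The recorded fractions tend to $\alpha$. By Lemma \ref{lem_kill}, $|\sigma(v,r',0)|\to0$ along them, and hence $|S_-(v,r')|\to0$. The $2Q_{j+1}$ band edges at frequency $r'$ are $1/Q_{j+1}$-periodic and $\|v'\|_\infty$-Lipschitz in the phase. Therefore $|S_+(v,r')|\le|\sigma(v,r',0)|+\|v'\|_\infty$, which is eventually less than $1$. \qed

\appendix

\section{Slow passage through closed gaps}

\begin{lemma}\label{lem_av}
Let $K_n$ be finitely many $2\times2$ matrices with $\sum\|K_n\|\le C$. Suppose that each $K_n$, and each partial sum $\Sigma_n$ of their off-diagonal parts, has norm at most $x$, where $x$ is small. Then $\prod(I+K_n)=\prod(I+K_n^{\rm diag})+O(x)$.
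\end{lemma}

\begin{proof}
Multiply the identities $(I+\Sigma_n)^{-1}(I+K_n)(I+\Sigma_{n-1})=I+K_n^{\rm diag}+O(x\|K_n\|)$.
\end{proof}

\begin{lemma}\label{lem_adiab}
Let $\alpha=p/q$ and $v\in\mathcal C^1$. For a.e. $E\in S_-(\alpha)$, the monodromy of $H_{\alpha,\theta}$ is elliptic for all but finitely many $\theta$, and there is a continuous function $m_*$ on $\T$ with $\im m_*>0$ and $m_*=E-v-1/m_*(\cdot-\alpha)$.

Further, fix $t>0$. Let $\beta=\alpha+h\to\alpha$ along a sequence with $h\neq0$, and let $\theta_0=\theta_0(\beta)$ be arbitrary phases. If $H_{\beta,\theta_0}\varphi=E\varphi$ and $\varphi_1/\varphi_0=m_*(\theta_0)$, then
\[
\max_{0\le n\le t/|h|}\big|\varphi_{n+1}/\varphi_n-m_*(\theta_0+n\beta)\big|\to0
\]
in measure, as a function of $E\in S_-(\alpha)$.
\end{lemma}

\begin{proof}
Let $A(\theta,E)$ be the monodromy at frequency $\alpha$, acting on $(u_1,u_0)$. Its eigenvalues are $e^{\pm i\Phi}$. Where it is elliptic, let $m_*$ be its fixed point in the upper half plane.

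Near a point where $\tr A=\pm2$ and $A\ne\pm I$ we have $\partial_E\tr A\ne0$, so the band edge is a $\mathcal C^1$ function of $\theta$. If the energy lies in $S_-(\alpha)$, it is a critical value of this function. By Sard's theorem such energies form a null set.

The points where $A=\pm I$ lie on the graphs of the $q-1$ Dirichlet eigenvalues $\mu(\theta)$, which are $\mathcal C^1$. Discard the critical values of each $\mu$, and its values at the isolated points of $\{\theta:A(\theta,\mu(\theta))=\pm I\}$. For a remaining $E$ there are finitely many phases $\theta_*$ with $A=\pm I$. At each of them $\partial_\theta A=-\mu'\partial_EA$ with $\mu'\ne0$. The traceless matrix $A^{-1}\partial_EA$ has positive determinant, namely the Gram determinant of two independent solutions over a period. Hence
\[
\pm A(\theta,E)=I+(\theta-\theta_*)J_*+o(\theta-\theta_*),\qquad\tr J_*=0,\quad\det J_*>0 .
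\]
So $m_*$ extends continuously to $\theta_*$, and $|\sin\Phi|\asymp|\theta-\theta_*|$ nearby. This proves the first part.

For the second part, fix $K$. We may restrict to those $E$ for which $m_*$ stays within hyperbolic distance $K$ of $i$, there are at most $K$ phases $\theta_*$, and $K|\sin\Phi|\ge\min(1,\dist(\theta,\{\theta_*\}))$. Constants may now depend on $v,q,K,t$. It suffices to consider sites which are multiples of $q$. The $q$-step matrices at frequency $\beta$ are $A(\theta_n,E)+O(h)$, where $\theta_n=\theta_0+nqh$, and this also holds for complex $E$. For real $E$ they are hyperbolic isometries, so the errors made on successive stretches of the orbit add up.

Fix a large $\Lambda$. The orbit visits the intervals $|\theta-\theta_*|\le K\Lambda|h|^{1/2}$ a bounded number of times, for $O(\Lambda|h|^{-1/2})$ steps. Each of these steps moves $m_*(\theta_*)$ by $o(|h|^{1/2})$. So these visits contribute $o(1)$.

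For each dyadic $s\in[\Lambda|h|^{1/2},1]$, divide the $(\theta,E)$ plane into dyadic squares of side $cs$, with $c$ small. Keep those squares which contain a point with $E$ as above and $s/2<|\sin\Phi|\le s$. At that point the traceless part of $A$ has norm $O(s)$ and determinant $\sin^2\Phi$, and it is a Lipschitz function. So $|\sin\Phi|\asymp s$ on the doubled square, also for complex $E$. In particular, each row contains a bounded number of kept squares.

Let $B(\theta,E)$ be the matrix whose columns are $(m_*,1)/\sqrt{\im m_*}$ and its conjugate. It is a smooth function of $s^{-1}$ times the traceless part of $A$. On a kept square, in the frames $B(\theta_n,E)$, the $n$th step is therefore
\[
\begin{pmatrix}e^{i\Phi_n}&0\\0&e^{-i\Phi_n}\end{pmatrix}(I+K_n)\in SU(1,1),\qquad\|K_n\|+s\|\partial_EK_n\|\le C|h|/s .
\]
On the square, $\partial_E\Phi$ has constant sign, $|\partial_E\Phi|\ge q/2$ by Fact \ref{fact_floquet}, and $|\partial_E^2\Phi|\le C/s$.

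One crossing of the square takes $O(s/|h|)$ steps. Put $x=|h|/s^2\le\Lambda^{-2}$. After conjugating the rotations away, the off-diagonal entries of $K_n$ become $\kappa_n\exp(2i\sum_{l<n}\Phi_l)$ and its conjugate, where $\kappa_n$ is an entry of $K_n$. Integrate by parts once in $E$. The average over the row of the $n$th such term times the conjugate of the $n'$th is then at most
\[
C\,(h/s)^2\min\{1,(s|n-n'|)^{-1}\}.
\]
So each partial sum has mean square at most $Cx\log(1/x)\le Cx^{1/2}$. Apply Chebyshev's inequality to $\lceil x^{-1/8}\rceil$ equally spaced partial sums. It shows that all partial sums are $O(x^{1/8})$, outside a set of energies of relative measure $O(x^{1/8})$ in the row. For the other energies, Lemma \ref{lem_av} shows that any part of the crossing contributes an error $O(x^{1/8})$.

Each square is crossed a bounded number of times. For a given $E$, the maximal kept squares cover all phases outside the intervals treated above. Summing over $s$, the total error is $O(\Lambda^{-1/4})+o(1)$ outside a set of measure $O(\Lambda^{-1/4})$. Now let $\Lambda\to\infty$.
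\end{proof}

\end{document}
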